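\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\De}{\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Cov}{\mathrm{Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\title{Domination of spin systems by the Ising ferromagnet and the optimal high temperature criterion for pair interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

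\begin{abstract}
We determine, on every locally finite graph, the interaction strengths for which all spin systems with pair interactions have a unique Gibbs measure. They are exactly those for which the Ising ferromagnet does. For arbitrary spin spaces, interactions and external fields, we show that two boundary conditions can be coupled so that their disagreements are dominated by a cluster of the FK--Ising model. This extends the Ding--Song--Sun inequality from ferromagnets to all pair interactions of bounded strength. We also dominate unbounded vector spins in weakly convex potentials by a scalar ferromagnet, and obtain a logarithmic Sobolev inequality whenever the latter has bounded susceptibility. The proofs apply Conforti's analysis of coupling by reflection along Hamilton--Jacobi--Bellman characteristics to one site at a time.
\end{abstract}

\section{Introduction and statement of the main results}

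A spin system with pair interactions on a finite set $\Lambda$ is a probability measure
\begin{equation}\label{eq:system}
\mu(\De\sigma)\propto\exp\Big(\sum_{\{i,j\}\subset\Lambda}W_{ij}(\sigma_i,\sigma_j)\Big)\prod_{i\in\Lambda}\nu_i(\De\sigma_i).
\end{equation}
External fields are included in the single-site laws $\nu_i$. We call \emph{strength} of $W_{ij}$ one quarter of its largest mixed difference, see \eqref{eq:strength}. Thus the Ising interaction $Jst$ has strength $|J|$. By Dobrushin's theorem \cite{Dob}, boundary conditions have no influence at large distances when the strengths are small enough. This paper is concerned with the optimal form of that statement: \emph{on a given graph, up to which strength do uniqueness and spatial mixing hold for all systems of the form \eqref{eq:system}?}

Consider $\Z^d$ with nearest neighbour interactions of strength at most $\beta$. The Ising ferromagnet shows that $\beta\leq\beta_c$ is necessary, where $\beta_c$ is its critical inverse temperature. The general sufficient conditions do not reach this value. Dobrushin's criterion gives $2d\tanh\beta<1$, and disagreement percolation \cite{vdBM} compares the system with Bernoulli percolation. The recursions of Weitz \cite{Wei} and of Gamarnik and Katz \cite{GK} lead to the tree condition $(2d-1)\tanh\beta<1$. For Ising spins, $2d-1$ can be replaced by the connective constant \cite{SSY}. On $\Z^2$ these three explicit bounds on $\tanh\beta$ are $0.25$, $0.333$ and $0.379$, while $\tanh\beta_c=\sqrt2-1\approx0.414$.

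The value $\beta_c$ has been reached for special classes. Newman \cite{New} treated Ising spins with couplings of either sign and no external field. Ding, Song and Sun \cite{DSS} treated ferromagnetic couplings with an arbitrary field $g$, by proving that
\begin{equation}\label{eq:DSS}
\langle s_o\rangle_{g+h}-\langle s_o\rangle_{g-h}\leq2\langle s_o\rangle_h\qquad\text{for all }h\geq0.
\end{equation}
Bauerschmidt and Dagallier \cite{BD1,BD2} used \eqref{eq:DSS} to prove logarithmic Sobolev inequalities (LSI) up to the critical point for the Ising model and, through the Simon--Griffiths approximation \cite{SG}, for the scalar $\varphi^4$ model. To our knowledge, the question has remained open for frustrated Ising models in a field, and for general spin spaces.

Our first result, Theorem \ref{thm:bounded}, answers it: the zero field ferromagnet is the worst case among all systems \eqref{eq:system}, on every graph. Our second result, Theorem \ref{thm:unbounded}, is the corresponding statement for unbounded vector spins. There the single-site potential enters only through its convexity profile
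\[
\kappa_V(r)=\inf\{|x-y|^{-2}\langle\nabla V(x)-\nabla V(y),x-y\rangle:|x-y|=r\}.
\]
It yields the LSI of Theorem \ref{thm:LSI}.

The method comes from Conforti's work on Schr\"odinger potentials \cite{Con}. He proved that the bound $\kappa_g(r)\geq-2r^{-1}L^{1/2}\tanh(rL^{1/2}/2)$ is preserved by the Hamilton--Jacobi--Bellman (HJB) flow. His proof couples two characteristics by reflection \cite{LR}. The gradient of the solution is a martingale along each of them, and the unit vector joining them has finite variation. Hence the increment of the gradient along that vector is a supermartingale. Related arguments appear in the proofs of the fundamental gap conjecture \cite{AC,GLL}. Time-dependent profiles, and comparisons between two different functions, are developed in \cite{CCE}.

Our starting point is that Conforti's hyperbolic tangent is the magnetization of a single Ising spin. We replace this spin by one spin of an interacting ferromagnet, and we run the coupling in the external field of one site. We stop when the two fields meet or when the spin becomes pinned. In both cases we are left with a smaller instance of the same problem. This induction scheme, in which the perturbation at a vertex is reduced to its two extreme values and pinned vertices are deleted, is taken from \cite{DSS}. The coupling is what carries it beyond ferromagnets and beyond two-valued spins.

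\paragraph{Organization} The rest of this section contains the assumptions and the results. Section \ref{sec:HJB} proves two-point bounds for the HJB flow. Section \ref{sec:comparison} derives the two comparison theorems from them, and Section \ref{sec:LSI} proves the LSI. Two auxiliary lemmas are in the Appendix.

\begin{assumption}\label{ass}
The set $\Lambda$ is finite, and $(K_{ij})_{i,j\in\Lambda}$ is a symmetric matrix with nonnegative entries and zero diagonal. We work in one of two settings.
\begin{enumerate}
\item[$(\mathbf{H1})$] Each $\nu_i$ is a Borel probability measure on a Polish space $S_i$. The functions $W_{ij}(s,t)=W_{ji}(t,s)$ are bounded and Borel, and for all $s,s'\in S_i$ and $t,t'\in S_j$,
\begin{equation}\label{eq:strength}
W_{ij}(s,t)-W_{ij}(s',t)-W_{ij}(s,t')+W_{ij}(s',t')\leq4K_{ij}.
\end{equation}
\item[$(\mathbf{H2})$] The $n\times n$ matrices $J_{ij}=J_{ji}^{\top}$ satisfy $\|J_{ij}\|_{\rm op}\leq K_{ij}$. The potentials $V_i\in C^2(\R^n)$ and $\bar V_i\in C^2(\R)$ have gradients of polynomial growth. Each $\bar V_i$ is even, $\bar V_i''(s)\to+\infty$ as $|s|\to\infty$, and
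\begin{equation}\label{eq:profile}
\kappa_{V_i}(r)\geq2r^{-1}\bar V_i'(r/2)\qquad\forall r>0.
\end{equation}
\end{enumerate}
\end{assumption}

\paragraph{The Ising ferromagnet and its random cluster model} For $h\in[0,\infty)^\Lambda$, let $\langle\cdot\rangle_h$ be the expectation for the law on $\{-1,1\}^\Lambda$ with weights $\exp(\sum_{\{i,j\}}K_{ij}s_is_j+\sum_ih_is_i)$. Add a ghost vertex $\gh$ and put $K_{i\gh}=h_i$. The FK--Ising measure $\phi_h$ is the law on sets $\omega$ of edges of the complete graph on $\Lambda\cup\{\gh\}$ given by
\[
\phi_h(\omega)\propto2^{k(\omega)}\prod_{\{i,j\}\in\omega}\big(e^{2K_{ij}}-1\big),
\]
where $k(\omega)$ is the number of connected components. Let $\cC(\omega)\subset\Lambda$ be the set of sites connected to $\gh$. It is classical that $\phi_h(i\in\cC)=\langle s_i\rangle_h$, see \cite[Ch.~1]{Gri}.

\paragraph{Comparison for bounded interactions} We write $\osc f=\sup f-\inf f$ and $D(\sigma,\hat\sigma)=\{i:\sigma_i\neq\hat\sigma_i\}$. The marginal of $\mu$ on $A\subset\Lambda$ is $\mu_A$, and the total variation distance is the supremum over events.

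\begin{theorem}\label{thm:bounded}
Assume $(\mathbf{H1})$ and let $\mu$ be given by \eqref{eq:system}. Let $\hat\mu\propto\exp(\sum_if_i(\sigma_i))\mu$, where the $f_i$ are Borel functions with $\osc f_i\leq4h_i$. Then there is a coupling of $\mu$ and $\hat\mu$ under which $D(\sigma,\hat\sigma)$ is stochastically dominated by $\cC$ under $\phi_h$. In particular, for all $A\subset\Lambda$,
\begin{equation}\label{eq:TV}
\|\mu_A-\hat\mu_A\|_{\rm TV}\leq\phi_h(\cC\cap A\neq\emptyset)\leq\sum_{i\in A}\langle s_i\rangle_h.
\end{equation}
\end{theorem}

For a ferromagnetic Ising model and $A=\{o\}$, the bound \eqref{eq:TV} is \eqref{eq:DSS}. It is an equality when the two fields are $-h$ and $h$.

Now let the set of sites be countable, with finitely many nonzero entries in each row of $K$, and let $W_{ij}=0$ whenever $K_{ij}=0$. For a finite $\Lambda$ and a configuration $\eta$ outside it, let $\mu^{\Lambda,\eta}$ be \eqref{eq:system} with $\nu_i$ tilted by $\exp(\sum_{j\notin\Lambda}W_{ij}(\cdot,\eta_j))$. A Gibbs measure is a law having these kernels as conditional distributions. No translation invariance is assumed.

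\begin{cor}\label{cor:threshold}
Every system satisfying $(\mathbf{H1})$ has at most one Gibbs measure if and only if this holds for the zero field Ising ferromagnet with couplings $K$. On $\Z^d$, $d\geq2$, with $K_{ij}=\beta\mathbf 1_{|i-j|=1}$, the following hold.
\begin{enumerate}[(i)]
\item All such systems have at most one Gibbs measure if and only if $\beta\leq\beta_c$.
\item If $\beta<\beta_c$, there are $C,c>0$ depending only on $d$ and $\beta$ such that, whenever $A\subset\Lambda$ and $\eta,\hat\eta$ differ only at one site $w\notin\Lambda$,
\[
\big\|\mu^{\Lambda,\eta}_A-\mu^{\Lambda,\hat\eta}_A\big\|_{\rm TV}\leq C\sum_{i\in A}e^{-c|i-w|}.
\]
\end{enumerate}
\end{cor}

\begin{remark}
The corollary covers every realization of an Ising spin glass with $|J_{ij}|\leq\beta$, in every external field. The Potts interaction $\beta\mathbf 1_{s=t}$ has strength $|\beta|/2$. Hence ferromagnetic and antiferromagnetic Potts models on $\Z^d$, with any number of colours and any site-dependent fields, satisfy (ii) for $|\beta|<2\beta_c$. This threshold is exact, since the laws $\nu_i$ may be carried by two colours. For finite spin spaces and translation invariant interactions, (ii) is the mixing condition of Dobrushin and Shlosman \cite{DS}.
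\end{remark}

\paragraph{Comparison for weakly convex spins} Under $(\mathbf{H2})$, for fields $x\in(\R^n)^\Lambda$ and $h\in\R^\Lambda$, define
\begin{align*}
\mu_x(\De\sigma)&\propto\exp\Big(\sum_{\{i,j\}}\langle\sigma_i,J_{ij}\sigma_j\rangle+\sum_i\big(\langle x_i,\sigma_i\rangle-V_i(\sigma_i)\big)\Big)\De\sigma&&\text{on }(\R^n)^\Lambda,\\
\bar\mu_h(\De s)&\propto\exp\Big(\sum_{\{i,j\}}K_{ij}s_is_j+\sum_i\big(h_is_i-\bar V_i(s_i)\big)\Big)\De s&&\text{on }\R^\Lambda.
\end{align*}
These measures are well defined, because \eqref{eq:profile} forces $V_i(z)/|z|^2\to\infty$ as $|z|\to\infty$.

\begin{theorem}\label{thm:unbounded}
Assume $(\mathbf{H2})$. Let $x,\hat x$ be two fields and put $h_i=|\hat x_i-x_i|/2$. If $c_i\geq0$ and $|a(\sigma)-a(\hat\sigma)|\leq\sum_ic_i|\sigma_i-\hat\sigma_i|$ for all $\sigma,\hat\sigma$, then
\begin{equation}\label{eq:W1}
|\mu_{\hat x}(a)-\mu_x(a)|\leq2\sum_ic_i\,\bar\mu_h(s_i).
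\end{equation}
In particular, for all $x$ and all $i,j\in\Lambda$,
\begin{equation}\label{eq:cov}
\|\Cov_{\mu_x}(\sigma_i,\sigma_j)\|_{\rm op}\leq\bar\mu_0(s_is_j).
\end{equation}
\end{theorem}

\begin{remark}
For $n=1$, the choice $V_i=\bar V_i$ satisfies \eqref{eq:profile} when $\bar V_i'$ is convex on $[0,\infty)$. Indeed, the integral of $\bar V_i''$ over an interval of given length is then smallest for the centred interval. This is the convexity condition of Ellis, Monroe and Newman \cite{EMN}. So \eqref{eq:DSS} holds for their ferromagnets, under the growth conditions in $(\mathbf{H2})$, and \eqref{eq:cov} is attained at $x=0$.
\end{remark}

We say that $\mu$ satisfies LSI with constant $C$ if $\Ent_\mu(f)\leq\frac C2\mu(|\nabla f|^2/f)$ for all positive $f\in C^1$, where $\Ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$.

\begin{theorem}\label{thm:LSI}
Assume $(\mathbf{H2})$ and set
\[
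\chi=\max_i\sum_j\bar\mu_0(s_is_j),\qquad T=1+\max_i\sum_jK_{ij}+\max_i\max\{0,-\bar V_i''(0)\}.
\]
Then $\mu_x$ satisfies LSI with constant $e^{\chi T}$, for every field $x$.
\end{theorem}

\begin{remark}
Let $V_i(z)=\lambda|z|^4/4+m|z|^2/2$ with $\lambda>0$ and $m\in\R$. Since
\[
\langle|y|^2y-|z|^2z,y-z\rangle=\tfrac12(|y|^2+|z|^2)|y-z|^2+\tfrac12(|y|^2-|z|^2)^2\geq\tfrac14|y-z|^4,
\]
condition \eqref{eq:profile} holds with $\bar V_i(s)=\lambda s^4/4+ms^2/2$. Thus the $n$-component lattice $\varphi^4$ model satisfies LSI whenever the scalar model with the same parameters has bounded susceptibility. The constant is uniform in the volume, in $n$, in the external field and in the signs of the couplings.
\end{remark}

\begin{remark}
Our thresholds are optimal over the classes in Assumption \ref{ass}. A particular model, such as the $O(n)$ model in zero field, may have a larger uniqueness region. Hard constraints and many-body interactions are not covered.
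\end{remark}

\section{Invariant two-point bounds for the HJB flow}\label{sec:HJB}

Let $(P_t)$ be the semigroup of standard Brownian motion. Call $g\in C^1(\R^n)$ \emph{admissible} if it is bounded below and $\nabla g$ has polynomial growth. For such $g$, for continuous $b$ of polynomial growth and for $t\in[0,1]$, set
\[
U^g_t=-\log P_{1-t}e^{-g},\qquad b^g_t=\frac{P_{1-t}(be^{-g})}{P_{1-t}e^{-g}}.
\]
Then $\nabla U^g_t=(\nabla g)^g_t$. These functions are continuous on $[0,1]\times\R^n$. For $t<1$ they are smooth and solve
\begin{equation}\label{eq:HJB}
\partial_tU^g_t+\tfrac12\Delta U^g_t-\tfrac12|\nabla U^g_t|^2=0,\qquad
\partial_tb^g_t+\tfrac12\Delta b^g_t-\langle\nabla U^g_t,\nabla b^g_t\rangle=0.
\end{equation}
A \emph{characteristic} is a solution of $\De X_t=-\nabla U^g_t(X_t)\De t+\De B_t$ started from a point. It is a Doob transform of Brownian motion, and its law has a bounded density proportional to $e^{-g(X_1)}$ with respect to Wiener measure. Hence $\sup_t|X_t|$ has all moments. Moreover $b^g_t(X_t)=\E[b(X_1)\mid\mathcal F_t]$ is a square integrable martingale, and so is $\nabla U^g_t(X_t)$.

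The next theorem compares two solutions on $\R^n$ with one solution on $\R$. Unlike in \cite{Con}, the bound need not vanish on the diagonal. Its validity there is a hypothesis, which the induction of Section \ref{sec:comparison} will supply.

\begin{theorem}\label{thm:flow}
Let $g,\hat g$ be admissible on $\R^n$ and let $\bar g$ be admissible on $\R$. Put $w_t=\partial_\rho U^{\bar g}_t$ and assume that $\partial_\rho w_t\geq-L$ on $[0,1)\times\R$ for some $L\geq0$. Let $b,\hat b,\bar b$ be continuous with polynomial growth, and abbreviate $b_t=b^g_t$, $\hat b_t=\hat b^{\hat g}_t$ and $\bar b_t=\bar b^{\bar g}_t$. Assume that $\bar b_t$ is nonnegative and nondecreasing on $[0,\infty)$ for all $t<1$.

For $t\in[0,1]$, $z\in\R^n$, $\rho\geq0$, a unit vector $\be$ and $\hat z=z+2\rho\be$, consider the inequalities
\begin{align}
\langle\nabla U^{\hat g}_t(\hat z)-\nabla U^g_t(z),\be\rangle&\geq2w_t(\rho),\label{eq:C1}\\
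\hat b_t(\hat z)-b_t(z)&\leq2\bar b_t(\rho).\label{eq:C2}
\end{align}
If both hold whenever $t=1$ and whenever $\rho=0$, then both hold for all $(t,z,\rho,\be)$.
\end{theorem}

\begin{proof}
Fix $t_0<1$ and $z\neq\hat z$. Let $X$ and $\hat X$ be characteristics for $g$ and $\hat g$, started at time $t_0$ from $z$ and $\hat z$, and driven by $B$ and $\hat B$. Put
\[
R_t=\tfrac12|\hat X_t-X_t|,\qquad\be_t=\frac{\hat X_t-X_t}{2R_t},\qquad\tau=\inf\{t\geq t_0:R_t=0\}\wedge1.
\]
We take $\De\hat B_t=\De B_t-2\be_t\langle\be_t,\De B_t\rangle$ before $\tau$, and $\De\hat B_t=\De B_t$ afterwards. The coefficients are locally Lipschitz off the diagonal, and $\hat B$ is a Brownian motion by L\'evy's theorem. So each component is a characteristic and the pair does not explode.

Let $\delta_t=\nabla U^{\hat g}_t(\hat X_t)-\nabla U^g_t(X_t)$, which is a square integrable martingale. Let $F_t=\frac12\langle\delta_t,\be_t\rangle$ and $\De\beta_t=\langle\be_t,\De B_t\rangle$. For $t<\tau$ we have $\De(\hat X_t-X_t)=-\delta_t\De t-2\be_t\De\beta_t$. The noise is radial. Along rays, $y\mapsto|y|$ is linear and $y\mapsto y/|y|$ is constant. It\^o's formula therefore gives
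\begin{equation}\label{eq:polar}
\De R_t=-F_t\De t-\De\beta_t,\qquad\De\be_t=-\frac{\delta_t^\perp}{2R_t}\De t,
\end{equation}
where $\delta_t^\perp=\delta_t-\langle\delta_t,\be_t\rangle\be_t$. As $\be_t$ has finite variation,
\[
\De F_t=-\frac{|\delta^\perp_t|^2}{4R_t}\De t+\tfrac12\langle\be_t,\De\delta_t\rangle.
\]
Differentiating \eqref{eq:HJB} gives $\partial_tw+\frac12\partial_\rho^2w=w\,\partial_\rho w$. With $Z_t=F_t-w_t(R_t)$, we deduce from \eqref{eq:polar} that
\[
\De w_t(R_t)=-\partial_\rho w_t(R_t)\,(Z_t\De t+\De\beta_t).
\]
Consequently
\[
\Gamma_t=\exp\Big(-\int_{t_0}^t\partial_\rho w_s(R_s)\De s\Big)Z_t
\]
is a local supermartingale on $[t_0,\tau)$.

The exponential factor lies in $(0,e^L]$. The function $U^{\bar g}_t(\rho)+L\rho^2/2$ is convex, and $\inf\bar g\leq U^{\bar g}_t\leq P_{1-t}\bar g$ by Jensen's inequality. Hence $w_t$ has polynomial growth uniformly in $t$. Together with Doob's inequality for $\delta$, this shows that $\sup_{t<\tau}|\Gamma_t|$ is integrable. At time $\tau$, either $\tau=1$ or $R_\tau=0$. The hypothesis and continuity then give $\liminf_{t\uparrow\tau}\Gamma_t\geq0$. Localization and Fatou's lemma yield $\Gamma_{t_0}\geq0$. This proves \eqref{eq:C1} everywhere.

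In particular $Z_t\geq0$ for all $t<\tau$. By \eqref{eq:HJB} and \eqref{eq:polar},
\[
\De\bar b_t(R_t)=-\partial_\rho\bar b_t(R_t)\,(Z_t\De t+\De\beta_t).
\]
Since $\partial_\rho\bar b_t\geq0$, the process $\bar b_t(R_t)$ is a nonnegative local supermartingale on $[t_0,\tau)$. On the other hand, $\hat b_t(\hat X_t)-b_t(X_t)$ is a square integrable martingale. Using \eqref{eq:C2} at time $\tau$ and Fatou's lemma, we obtain
\[
\hat b_{t_0}(\hat z)-b_{t_0}(z)=\E\big[\hat b_\tau(\hat X_\tau)-b_\tau(X_\tau)\big]\leq2\E\big[\bar b_\tau(R_\tau)\big]\leq2\bar b_{t_0}(R_{t_0}).\qedhere
\]
\end{proof}

For bounded interactions we need a stationary version. The function $-\log\cosh(z)+t/2$ solves the HJB equation, and its characteristics have drift $\tanh$. The terminal time is now infinite.

\begin{lemma}\label{lem:stationary}
Let $\theta,\hat\theta\in\R$ and $\bar\theta\geq0$ satisfy $\hat\theta-\theta\leq2\bar\theta$. Let $b,\hat b,\bar b$ be affine functions of $\tanh(\cdot+\theta)$, $\tanh(\cdot+\hat\theta)$ and $\tanh(\cdot+\bar\theta)$ respectively, with $\bar b$ nondecreasing. Assume that
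\begin{enumerate}[(a)]
\item $\hat b(z)-b(z)\leq\bar b(0)$ for all $z\in\R$;
\item $\hat b(\hat z)-b(z)\leq\bar b(+\infty)$ for all $z,\hat z\in\{-\infty,+\infty\}$.
\end{enumerate}
Then $\hat b(z+2\rho)-b(z)\leq\bar b(\rho)$ for all $z\in\R$ and $\rho\geq0$.
\end{lemma}

\begin{proof}
Start $X$ from $z$ and $\hat X$ from $z+2\rho$, with
\[
\De X_t=\tanh(X_t+\theta)\De t+\De B_t,\qquad\De\hat X_t=\tanh(\hat X_t+\hat\theta)\De t-\De B_t.
\]
Put $R_t=(\hat X_t-X_t)/2$ and $\tau=\inf\{t:R_t=0\}\in[0,\infty]$. Since $\frac12\tanh''+\tanh\cdot\tanh'=0$, the processes $\tanh(X_t+\theta)$ and $\tanh(\hat X_t+\hat\theta)$ are bounded martingales.

The function $\tanh'$ is even and decreases on $[0,\infty)$. Hence $\tanh q-\tanh p\leq2\tanh((q-p)_+/2)$ for all $p,q$. Before $\tau$, the drift of $R$ is therefore at most $\tanh(R_t+\bar\theta)$, and $\tanh(R_{t\wedge\tau}+\bar\theta)$ is a bounded supermartingale. It follows that
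\[
N_t=\hat b(\hat X_{t\wedge\tau})-b(X_{t\wedge\tau})-\bar b(R_{t\wedge\tau})
\]
is a bounded submartingale.

On $\{\tau<\infty\}$ its limit is nonpositive by (a). On $\{\tau=\infty\}$, each of the three hyperbolic tangents above converges and has finite quadratic variation. If $Y_t$ denotes any of them, that variation equals $\int_0^\infty(1-Y_t^2)^2\De t$, so the limit is $\pm1$. Thus $R_t\to+\infty$, while $X_t$ and $\hat X_t$ converge to $+\infty$ or $-\infty$. By (b) the limit of $N_t$ is again nonpositive. Hence $N_0\leq0$.
\end{proof}

\section{Comparison with the ferromagnet}\label{sec:comparison}

Both theorems are proved by induction on the pair
\begin{equation}\label{eq:order}
\big(|\Lambda|,\ \#\{i:h_i>0\}\big),
\end{equation}
ordered lexicographically. At each stage the statement is quantified over all systems allowed by the relevant assumption.

\subsection{Bounded interactions: proof of Theorem \ref{thm:bounded}}

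We first prove the dual form of the theorem.

\begin{prop}\label{prop:dual}
In the setting of Theorem \ref{thm:bounded}, let $G$ be a nondecreasing function on the subsets of $\Lambda$. Let $a,\hat a$ be bounded Borel functions such that
\begin{equation}\label{eq:dual}
\hat a(\hat\sigma)-a(\sigma)\leq G(D(\sigma,\hat\sigma))\qquad\forall\sigma,\hat\sigma.
\end{equation}
Then $\hat\mu(\hat a)-\mu(a)\leq\phi_h[G(\cC)]$.
\end{prop}

\begin{proof}
If $h=0$, which includes the case $\Lambda=\emptyset$, then $\hat\mu=\mu$ and $\cC=\emptyset$. The claim follows from \eqref{eq:dual} with $\hat\sigma=\sigma$. Otherwise, fix a site $v$ with $h_v>0$.

\begin{itemize}
\item\underline{Step 1: reduction to a two-valued perturbation at $v$.} After subtracting a constant, $|f_v|\leq2h_v$. Since $\phi_h$ is continuous in $h_v$, we may increase $h_v$ slightly and assume that this inequality is strict. Define $\lambda:S_v\to(0,1)$ by
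\[
e^{f_v}=\lambda e^{2h_v}+(1-\lambda)e^{-2h_v}.
\]
We attach to the spin at $v$ a sign $\xi$. That is, we replace $S_v$ by $S_v\times\{-1,1\}$, the law $\nu_v$ by $\nu_v(\De s)[\lambda(s)\delta_1+(1-\lambda(s))\delta_{-1}]$, and $f_v$ by $2h_v\xi$. The functions $W_{vi},a,\hat a$ do not depend on $\xi$. The laws of the original spins under $\mu$ and $\hat\mu$ are unchanged. The set $D$ can only grow, so \eqref{eq:dual} still holds.

For $z\in\R$ let
\[
\mu^z\propto e^{z\xi}\mu,\qquad\hat\mu^z\propto\exp\Big(z\xi+\sum_{i\neq v}f_i(\sigma_i)\Big)\mu,\qquad b(z)=\mu^z(a),\qquad\hat b(z)=\hat\mu^z(\hat a).
\]
Then $\mu=\mu^0$ and $\hat\mu=\hat\mu^{2h_v}$. There are $\theta,\hat\theta\in\R$ with $\mu^z(\xi)=\tanh(z+\theta)$ and $\hat\mu^z(\xi)=\tanh(z+\hat\theta)$. Conditioning on $\xi$ shows that $b$ and $\hat b$ are affine functions of these two quantities.

Let $\bar b(\rho)$ be $\phi_h[G(\cC)]$ with $h_v$ replaced by $\rho\geq0$. By Lemma \ref{lem:FK}, it is a nondecreasing affine function of $\tanh(\rho+\bar\theta)$, where $\tanh\bar\theta$ is the probability of $\{v\in\cC\}$ at $\rho=0$. We now check the hypotheses of Lemma \ref{lem:stationary}.

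\item\underline{Step 2: the two fields at $v$ coincide.} The measure $\mu^z$ satisfies $(\mathbf{H1})$, and $\hat\mu^z$ is a perturbation of it with no term at $v$. The induction hypothesis applies with $h_v=0$ and gives (a). Apply it also with $a=\hat a=\xi$ and $G(D)=2\cdot\mathbf 1_{v\in D}$. This gives
\[
\tanh(z+\hat\theta)-\tanh(z+\theta)\leq2\tanh\bar\theta\qquad\forall z\in\R.
\]
Choosing $z=-(\theta+\hat\theta)/2$, we obtain $\hat\theta-\theta\leq2\bar\theta$.

\item\underline{Step 3: the spin at $v$ is pinned.} Let $s,\hat s$ be any two values of the enlarged spin at $v$. The conditional law $\mu(\cdot\mid\sigma_v=s)$ is a system on $\Lambda\setminus\{v\}$ satisfying $(\mathbf{H1})$. The law $\hat\mu^0(\cdot\mid\sigma_v=\hat s)$ is its perturbation by the functions
\[
f_i+W_{vi}(\hat s,\cdot)-W_{vi}(s,\cdot).
\]
By \eqref{eq:strength}, their oscillations are at most $4(h_i+K_{vi})$. The functions $a(s,\cdot)$ and $\hat a(\hat s,\cdot)$ satisfy \eqref{eq:dual} with $G(\cdot\cup\{v\})$ in place of $G$. The induction hypothesis on $\Lambda\setminus\{v\}$ and \eqref{eq:FKlimit} give
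\[
\hat\mu^0(\hat a\mid\sigma_v=\hat s)-\mu(a\mid\sigma_v=s)\leq\bar b(+\infty).
\]
Now $b(\pm\infty)=\mu(a\mid\xi=\pm1)$ and $\hat b(\pm\infty)=\hat\mu^0(\hat a\mid\xi=\pm1)$. Averaging the last inequality over $s$ and $\hat s$ therefore gives (b).
\end{itemize}
Lemma \ref{lem:stationary} with $z=0$ and $\rho=h_v$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $\Pi$ be the set of couplings of $\mu$ and $\hat\mu$. It is convex and weakly compact. Let $\mathcal G$ be the compact convex set of nondecreasing functions from the subsets of $\Lambda$ to $[0,1]$. For $G\in\mathcal G$, the cost $G(D(\sigma,\hat\sigma))$ is bounded and lower semicontinuous. Kantorovich duality \cite[Thm.~5.10]{Vil} and Proposition \ref{prop:dual} give $\min_{\pi\in\Pi}\pi[G(D)]\leq\phi_h[G(\cC)]$.

The function $(\pi,G)\mapsto\pi[G(D)]-\phi_h[G(\cC)]$ is affine in each variable, lower semicontinuous in $\pi$ and continuous in $G$. By Sion's minimax theorem \cite{Sion}, a single $\pi\in\Pi$ makes it nonpositive for all $G\in\mathcal G$. This is the stochastic domination. The choice $G(D)=\mathbf 1_{D\cap A\neq\emptyset}$ and a union bound give \eqref{eq:TV}.
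\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
By \eqref{eq:strength}, the measures $\mu^{\Lambda,\eta}$ and $\mu^{\Lambda,\hat\eta}$ are related as in Theorem \ref{thm:bounded}, with
\[
h_i=\sum_{j\notin\Lambda:\ \eta_j\neq\hat\eta_j}K_{ij}.
\]
By monotonicity in $h$, their marginals on $A$ are within $\sum_{i\in A}\langle s_i\rangle^+_\Lambda$ in total variation, where $+$ denotes the plus boundary condition. The same bound then holds for any two Gibbs measures. If the ferromagnet has a unique Gibbs measure, this sum tends to zero as $\Lambda$ exhausts the sites. The converse holds because the ferromagnet satisfies $(\mathbf{H1})$.

On $\Z^d$ the spontaneous magnetization vanishes exactly when $\beta\leq\beta_c$; for $\beta=\beta_c$ see \cite{Yang,ADS}. This proves (i). In (ii) we have $h_i=K_{iw}$. By spin flip symmetry, $\langle s_i\rangle_h$ is the two-point function between $i$ and $w$ of the zero field model on $\Lambda\cup\{w\}$ with free boundary condition. By Griffiths' inequality it is at most the infinite volume two-point function. The latter decays exponentially when $\beta<\beta_c$ \cite{ABF,DCT}.
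\end{proof}

\subsection{Weakly convex spins: proof of Theorem \ref{thm:unbounded}}

We use two properties of the scalar ferromagnet. By the FKG inequality \cite{FKG}, $\bar\mu_h(s_i)$ is nondecreasing in each coordinate of $h$. By evenness, it vanishes at $h=0$.

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
We argue by induction on \eqref{eq:order}. If $h=0$, both sides of \eqref{eq:W1} vanish. Otherwise fix $v$ with $h_v>0$. Let $\mathcal Z$ and $\bar{\mathcal Z}$ be the partition functions of the vector and scalar systems on $\Lambda\setminus\{v\}$, as functions of the fields. Define
\begin{equation}\label{eq:marginals}
\begin{split}
g(z)&=V_v(z)-\tfrac12|z|^2-\log\mathcal Z\big((x_i+J_{iv}z)_{i\neq v}\big),\\
\hat g(z)&=V_v(z)-\tfrac12|z|^2-\log\mathcal Z\big((\hat x_i+J_{iv}z)_{i\neq v}\big),\\
\bar g(\rho)&=\bar V_v(\rho)-\tfrac12\rho^2-\log\bar{\mathcal Z}\big((h_i+K_{iv}\rho)_{i\neq v}\big),
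\end{split}
\end{equation}
and
\[
b(z)=\mu_x(a\mid\sigma_v=z),\qquad\hat b(z)=\mu_{\hat x}(a\mid\sigma_v=z),\qquad\bar b(\rho)=\bar\mu_h\Big(\sum_ic_is_i\Bigm|s_v=\rho\Big).
\]
By Lemma \ref{lem:regularity}, the functions $g,\hat g,\bar g$ are admissible, $\partial_\rho w_t$ is bounded below, and $\bar b$ has linear growth. The functions $b$ and $\hat b$ are continuous. They have linear growth as well, by the induction hypothesis on $\Lambda\setminus\{v\}$ and the same lemma. We verify the remaining hypotheses of Theorem \ref{thm:flow}.

\begin{itemize}
\item\underline{Step 1: the flow as a change of parameters at $v$.} For $t<1$, let $\mu^{t,z}$ be obtained from $\mu_x$ by replacing
\[
V_v\ \text{ by }\ V_v+\frac{t}{2(1-t)}|\cdot|^2\qquad\text{and}\qquad x_v\ \text{ by }\ \frac z{1-t}.
\]
Define $\hat\mu^{t,z}$ from $\mu_{\hat x}$, and $\bar\mu^{t,\rho}$ from $\bar\mu_h$, in the same way. The new potentials still satisfy $(\mathbf{H2})$, since both sides of \eqref{eq:profile} increase by $t/(1-t)$. Under $\mu^{t,z}$, the spin $\sigma_v$ has density proportional to $\exp(-g(y)-|y-z|^2/(2(1-t)))$. The conditional law of the other spins given $\sigma_v$ is the same as under $\mu_x$. Therefore
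\begin{equation}\label{eq:identify}
b_t(z)=\mu^{t,z}(a),\qquad\nabla U^g_t(z)=\frac{z-\mu^{t,z}(\sigma_v)}{1-t}.
\end{equation}
The same formulas hold for the hatted system, and
\[
\bar b_t(\rho)=\sum_ic_i\,\bar\mu^{t,\rho}(s_i),\qquad w_t(\rho)=\frac{\rho-\bar\mu^{t,\rho}(s_v)}{1-t}.
\]
In particular, $\bar b_t$ is nonnegative and nondecreasing on $[0,\infty)$.

\item\underline{Step 2: the case $\rho=0$, $t<1$.} The measures $\mu^{t,z}$ and $\hat\mu^{t,z}$ have the same potentials and the same field at $v$. So the induction hypothesis applies to them, with $\bar\mu^{t,0}$ as the scalar model. By \eqref{eq:identify}, it gives \eqref{eq:C2} when applied to $a$, and \eqref{eq:C1} when applied to $\sigma\mapsto\langle\be,\sigma_v\rangle$.

\item\underline{Step 3: the case $t=1$.} Let $\hat z=z+2\rho\be$. For $i\neq v$ put
\[
m_i=\mu_x(\sigma_i\mid\sigma_v=z),\qquad\hat m_i=\mu_{\hat x}(\sigma_i\mid\sigma_v=\hat z),\qquad\bar m_i=\bar\mu_h(s_i\mid s_v=\rho).
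\]
The first two conditional laws are systems on $\Lambda\setminus\{v\}$ with fields $x_i+J_{iv}z$ and $\hat x_i+J_{iv}\hat z$. These fields are at distance at most $2(h_i+K_{iv}\rho)$. The third is the scalar system with fields $h_i+K_{iv}\rho$. The induction hypothesis and monotonicity in the fields give $|\hat m_i-m_i|\leq2\bar m_i$. Together with \eqref{eq:profile}, this yields
\[
\begin{split}
\langle\nabla\hat g(\hat z)-\nabla g(z),\be\rangle&=\langle\nabla V_v(\hat z)-\nabla V_v(z),\be\rangle-2\rho-\sum_{i\neq v}\langle J_{vi}(\hat m_i-m_i),\be\rangle\\
&\geq2\bar V_v'(\rho)-2\rho-2\sum_{i\neq v}K_{vi}\bar m_i=2\bar g'(\rho),
\end{split}
\]
which is \eqref{eq:C1}. Next, $|a(\hat z,\cdot)-a(z,\cdot)|\leq2c_v\rho$. The induction hypothesis applied to $a(z,\cdot)$ then gives
\[
\hat b(\hat z)-b(z)\leq2c_v\rho+2\sum_{i\neq v}c_i\bar m_i=2\bar b(\rho),
\]
which is \eqref{eq:C2}.
\end{itemize}
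Theorem \ref{thm:flow} now gives \eqref{eq:C2} at $t=0$, $z=x_v$, $\hat z=\hat x_v$ and $\rho=h_v$. By \eqref{eq:identify}, this reads $\mu_{\hat x}(a)-\mu_x(a)\leq2\sum_ic_i\bar\mu_h(s_i)$. Replacing $a$ by $-a$ completes the induction.

To obtain \eqref{eq:cov}, let $u,u'$ be unit vectors. Take $a=\langle u,\sigma_i\rangle$, and let $\hat x$ differ from $x$ by $\varepsilon u'$ at the site $j$. Divide \eqref{eq:W1} by $\varepsilon$ and let $\varepsilon\downarrow0$.
\end{proof}

\section{Logarithmic Sobolev inequality for weakly convex spins}\label{sec:LSI}

It is known that covariance bounds which are uniform in the external field imply LSI \cite{BD1,BD2,CE}. The new input here is \eqref{eq:cov}. We reproduce the stochastic localization argument of Chen and Eldan \cite{CE} in order to record the constant.

\paragraph{Uniform covariance bounds} For $t\geq0$ and $y\in(\R^n)^\Lambda$, let $\mu_{t,y}\propto\exp(\langle y,\sigma\rangle-t|\sigma|^2/2)\mu_x$.

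\begin{lemma}\label{lem:entropic}
Let $f$ be bounded above and below by positive constants. Then, for all $t\geq0$ and all $y$,
\[
|\Cov_{\mu_{t,y}}(f,\sigma)|^2\leq2\chi\,\mu_{t,y}(f)\,\Ent_{\mu_{t,y}}(f).
\]
\end{lemma}

\begin{proof}
The measure $\mu_{t,y}$ satisfies $(\mathbf{H2})$ with scalar potentials $\bar V_i+ts^2/2$. By the second Griffiths inequality \cite{Gin}, $\Cov(s_is_j,s_k^2)\geq0$ in any even ferromagnet at zero field. So the scalar two-point function is nonincreasing in $t$. By \eqref{eq:cov}, for every vector $u$,
\[
\langle u,\Cov_{\mu_{t,y}}(\sigma)u\rangle\leq\sum_{i,j}|u_i||u_j|\,\bar\mu_0(s_is_j)\leq\chi|u|^2.
\]
This holds for all $y$, so the Hessian of the logarithmic Laplace transform of $\mu_{t,y}$ is at most $\chi$ everywhere. With $m=\mu_{t,y}(\sigma)$ we get $\log\mu_{t,y}(e^{\langle u,\sigma-m\rangle})\leq\chi|u|^2/2$. Normalize $f$ so that $\mu_{t,y}(f)=1$. The variational formula for the entropy gives
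\[
\langle u,\Cov_{\mu_{t,y}}(f,\sigma)\rangle\leq\Ent_{\mu_{t,y}}(f)+\chi|u|^2/2.
\]
Optimizing over $u$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LSI}]
By truncation, it suffices to consider $f\in C^1$ bounded above and below by positive constants. Let $\sigma$ have law $\mu_x$, let $B$ be an independent Brownian motion, and put $Y_t=t\sigma+B_t$. The conditional law of $\sigma$ given $(Y_s)_{s\leq t}$ is $\mu_{t,Y_t}$. The martingale $M_t=\mu_{t,Y_t}(f)$ satisfies
\[
\De M_t=\langle\Cov_{\mu_{t,Y_t}}(f,\sigma),\De\tilde B_t\rangle,
\]
where $\tilde B_t=Y_t-\int_0^t\mu_{s,Y_s}(\sigma)\De s$ is a Brownian motion. Put
\[
H(t)=\E\big[\Ent_{\mu_{t,Y_t}}(f)\big]=\mu_x(f\log f)-\E[M_t\log M_t].
\]
It\^o's formula and Lemma \ref{lem:entropic} give
\[
H'(t)=-\tfrac12\E\big[|\Cov_{\mu_{t,Y_t}}(f,\sigma)|^2/M_t\big]\geq-\chi H(t).
\]
Hence $\Ent_{\mu_x}(f)=H(0)\leq e^{\chi T}H(T)$.

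Letting $r\downarrow0$ in \eqref{eq:profile} shows that $\nabla^2V_i\geq\bar V_i''(0)\mathrm I$. By the choice of $T$, the potential of $\mu_{T,y}$ has Hessian at least $\mathrm I$ for every $y$. The Bakry--\'Emery criterion \cite[Cor.~5.7.2]{BGL} then gives
\[
H(T)\leq\tfrac12\E\big[\mu_{T,Y_T}(|\nabla f|^2/f)\big]=\tfrac12\mu_x(|\nabla f|^2/f).\qedhere
\]
\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:FK}
Let $v\in\Lambda$ and let $G$ be nondecreasing. Let $\bar b(\rho)$ be $\phi_h[G(\cC)]$ with $h_v$ replaced by $\rho\geq0$. Let $\tanh\bar\theta$ be the probability of $\{v\in\cC\}$ at $\rho=0$. Then $\bar\theta\in[0,\infty)$, and $\bar b$ is a nondecreasing affine function of $\tanh(\rho+\bar\theta)$. Moreover,
\begin{equation}\label{eq:FKlimit}
\bar b(+\infty)=\phi'\big[G(\cC\cup\{v\})\big],
\end{equation}
where $\phi'$ is the FK--Ising measure on $\Lambda\setminus\{v\}$ with fields $h_i+K_{vi}$.
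\end{lemma}

\begin{proof}
Put $m=\tanh\bar\theta$. We have $m<1$, because the empty configuration has positive weight. Let $\omega$ be a configuration without the edge $\{v,\gh\}$. Adding that edge multiplies the weight of $\omega$ by $e^{2\rho}-1$ if $v\in\cC(\omega)$, and by $(e^{2\rho}-1)/2$ otherwise. As a function of $\rho$, the total weight is therefore proportional to
\[
1+(e^{2\rho}-1)\frac{1+m}2=\frac{1-m}2\big(1+e^{2(\rho+\bar\theta)}\big).
\]
The weighted sum of $G(\cC)$ is also affine in $e^{2\rho}$. So the ratio $\bar b$ is affine in $\tanh(\rho+\bar\theta)$.

For $\rho>0$, the derivative $\bar b'(\rho)$ is a positive multiple of the covariance between $G(\cC)$ and the indicator of $\{v,\gh\}\in\omega$. Both are increasing functions of $\omega$. The covariance is thus nonnegative by the FKG inequality for the random cluster model \cite[Thm.~3.8]{Gri}.

As $\rho\to\infty$, the edge $\{v,\gh\}$ becomes open with probability one, and we may identify $v$ with $\gh$. The edges $\{i,v\}$ and $\{i,\gh\}$ are then parallel. The total weight of having at least one of them open is $e^{2(h_i+K_{vi})}-1$. This proves \eqref{eq:FKlimit}.
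\end{proof}

\begin{lemma}\label{lem:regularity}
Assume $(\mathbf{H2})$. The magnetizations of the vector and scalar systems grow at most linearly in the fields. The functions in \eqref{eq:marginals} are admissible, and $\partial_\rho^2U^{\bar g}_t$ is bounded below on $[0,1)\times\R$. The constants here may depend on the whole system.
\end{lemma}

\begin{proof}
All single-site potentials grow faster than quadratically. So the logarithms of the partition functions are smooth convex functions of the fields, with at most quadratic growth. Their gradients, which are the magnetizations, therefore have at most linear growth. Since $V_v$ and $\bar V_v$ are superquadratic, $g,\hat g,\bar g$ are bounded below, and hence admissible.

A function on $\R$ whose second derivative tends to $+\infty$ is, for every $M$, the sum of an $M$-strongly convex function and a bounded function. Apply this to each $\bar V_i$, with $M$ larger than the norm of $K$. The scalar system is then a bounded perturbation of a strongly log-concave measure, uniformly in the fields. A perturbation $\psi$ of the potential multiplies variances by at most $e^{\osc\psi}$. By the Brascamp--Lieb inequality \cite{BL}, the Hessian of $\log\bar{\mathcal Z}$ is thus bounded, and so $\bar g''\to+\infty$ at infinity. In particular, $\bar g''\geq-C$ for some $C>0$, and $\bar g$ is the sum of a convex function and a bounded function $\psi$.

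With $\zeta=1-t$, we have $\partial_\rho^2U^{\bar g}_t(\rho)=\zeta^{-1}-\zeta^{-2}\mathrm{Var}$, where $\mathrm{Var}$ is the variance of the density proportional to $\exp(-\bar g(s)-(s-\rho)^2/(2\zeta))$. If $\zeta\leq1/(2C)$, then $\mathrm{Var}\leq\zeta/(1-C\zeta)$ by the Brascamp--Lieb inequality, and $\partial_\rho^2U^{\bar g}_t\geq-2C$. If $\zeta>1/(2C)$, then $\mathrm{Var}\leq e^{\osc\psi}\zeta$, and $\partial_\rho^2U^{\bar g}_t\geq-2Ce^{\osc\psi}$.
\end{proof}

\end{document}
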